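\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fB}{\mathfrak B}
\newcommand{\II}{\mathbb I}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Global well-posedness and scattering for Schr\"odinger maps into Hermitian symmetric spaces with radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

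\noindent{\bf Abstract:} Radial Schr\"odinger maps from $\R^2$ into the hyperbolic plane, and more generally into any complete Hermitian locally symmetric space, are shown to be global and to scatter in the Coulomb gauge, at every finite energy. The scattering operator is the identity. The spacetime norm grows at most exponentially with the energy, and exponential growth does occur for the hyperbolic plane.

\vskip0.4cm
\noindent{\bf R\'esum\'e:} Les applications de Schr\"odinger radiales de $\R^2$ dans un espace hermitien localement sym\'etrique complet sont globales et diffusent dans la jauge de Coulomb, pour toute \'energie finie. L'op\'erateur de diffusion est l'identit\'e. La norme espace-temps cro\^it au plus exponentiellement avec l'\'energie, et une telle croissance a lieu pour le plan hyperbolique.

\section{Introduction}

This paper concerns the Schr\"odinger map equation
\begin{equation}\label{sm}
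\left\{\begin{aligned}
u_t&=J(D_1\partial_1u+D_2\partial_2u)\quad\text{in }\R\times\R^2,\\
u(0)&=u_0 .
\end{aligned}\right.
\end{equation}
The target $(\cN,J)$ is a complete Hermitian locally symmetric space, that is, a complete K\"ahler manifold whose curvature tensor $R$ is parallel. For $\cN=\mathbb S^2$, (\ref{sm}) is the Heisenberg model of a ferromagnet. Other examples are the hyperbolic plane $\mathbb H^2$, compact Riemann surfaces of constant curvature, complex Grassmannians and bounded symmetric domains. The energy $E(u)=\frac12\int|\nabla u|^2dx$ is conserved, and is unchanged by the scaling of the equation.

\begin{definition}
A smooth map $u_0:\R^2\to\cN$ is regular if $D^k\nabla u_0\in L^2$ for all $k\ge0$. A smooth solution of (\ref{sm}) is regular if each of these norms is locally bounded in time.
\end{definition}

Suppose that $u=u(t,r)$ is radial, where $(r,\theta)$ are polar coordinates. Following Chang, Shatah and Uhlenbeck \cite{CSU}, let $q(t,r)\in\C^n$ be the coordinates of $\partial_ru$ in the Coulomb frame (see Section 2). Then $w=e^{i\theta}q$ solves a mass-critical equation with a non-local cubic term,
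\begin{equation}\label{nls}
iw_t+\Delta w=F(w):=i\Big(\int_{r}^\infty R(q,iq)\frac{d\rho}{\rho}-\frac12R(q,iq)\Big)w .
\end{equation}
For a surface of curvature $\kappa$ it reads
\begin{equation}\label{scalar}
iw_t+\Delta w=\kappa\Big(\int_r^\infty|q|^2\frac{d\rho}{\rho}-\frac12|q|^2\Big)w .
\end{equation}
We write $\cH$ for the space of functions $e^{i\theta}q(r)$ in $L^2(\R^2;\C^n)$. Since $|w|=|\nabla u|$, the mass $M(w)=\|w\|_{2}^2$ equals $2E(u)$.

\begin{definition}
Put $S_I(w)=\int_I\int_{\R^2}|w|^4dxdt$. A solution of (\ref{nls}) on an interval $I$ is a function $w\in C(I;\cH)$ that satisfies the Duhamel formula and has $S_{I'}(w)<\infty$ for all compact $I'\subset I$. We denote by $L(M)$ the supremum of $S_I(w)$ over all solutions of mass at most $M$.
\end{definition}

The local theory is that of the cubic Schr\"odinger equation; see \cite{CSU,GK} and Section 2.

\begin{theorem}[Local well-posedness]\label{local}
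Each $w_0\in\cH$ is the value at $t=0$ of a unique solution $w$ with maximal lifespan $I$. The interval $I$ is open, and the following hold.\\
$\bigstar$ (Mass) $M(w(t))$ is constant.\\
$\bigstar$ (Scattering) If $S_{[0,\sup I)}(w)<\infty$, then $\sup I=\infty$ and $e^{-it\Delta}w(t)$ has a limit $w_+$ in $L^2$ as $t\to\infty$. The same holds backward in time, with a limit $w_-$.\\
$\bigstar$ (Final data) Every $w_+\in\cH$ comes from exactly one solution with $S_{[T,\infty)}(w)<\infty$ for large $T$. This solution depends continuously on $w_+$. The same holds for $w_-$.\\
$\bigstar$ (Small data) $L(M)\lesssim M^2$ for small $M$.\\
$\bigstar$ (Persistence) If $w_0\in H^k$, then $w$ is continuous and bounded in $H^k$ on every interval $I'\ni0$ with $S_{I'}(w)<\infty$. If $w_0$ is a Schwartz function, then $w$ is smooth in $t$ with values in the Schwartz space.
\end{theorem}

Small-energy solutions of (\ref{sm}) were shown to be global in \cite{CSU} under symmetry, and by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT1} without symmetry when $\cN=\mathbb S^2$. For the targets $\mathbb S^2$ and $\mathbb H^2$, Dodson and Smith \cite{DS} reduced the large-data problem to a bound on $\nabla u$ in $L^4_{t,x}$. Large equivariant maps of non-zero equivariance class scatter below the energy $4\pi$ for $\mathbb S^2$ \cite{BIKT2}, and at all energies for $\mathbb H^2$ \cite{BIKT3}. On the other hand, non-radial maps into $\mathbb S^2$ can blow up \cite{MRR}, and can fail to scatter even below $4\pi$ \cite{CH,Wei}.

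For radial data one expects no threshold at all, as is the case for wave maps \cite{CTZ,St}. Gustafson and Koo \cite{GK} proved this for $\mathbb S^2$. They pointed out that their argument does not reach $\mathbb H^2$, and left that case open. It is also outside the scope of \cite{BIKT3}, and to our knowledge it has remained open. We settle it, together with the case of every other locally symmetric target.

\begin{theorem}\label{main}
Let $\cN$ be a complete Hermitian locally symmetric space.
\begin{enumerate}
\item[(i)] $L(M)<\infty$ for all $M$. Thus every $w_0\in\cH$ gives a global solution of (\ref{nls}), which scatters in both time directions.
\item[(ii)] Every regular radial map $u_0$ gives a unique global regular radial solution $u$ of (\ref{sm}). It satisfies $\iint|\nabla u|^4dxdt\le L(2E(u_0))$ and $\sup_{t}\|D^k\nabla u(t)\|_2<\infty$ for all $k$.
\item[(iii)] For every solution, $w_+=w_-$. The map $w_0\mapsto w_\pm$ is a mass-preserving homeomorphism of $\cH$ that conjugates the flow of (\ref{nls}) to $e^{it\Delta}$.
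\end{enumerate}
\end{theorem}

We also determine how fast $L$ can grow. Part (iii) above and the polynomial bound below appear to be new even for the sphere.

\begin{theorem}\label{growth}
There is a constant $C=C(\cN)$ such that $L(M)\le Ce^{CM}$. If $\cN$ has non-negative sectional curvature, then $L(M)\le C(1+M)^5$. If $\cN=\mathbb H^2$, then $L(M)\ge e^{cM}$ for some $c>0$ and all large $M$.
\end{theorem}

For $\mathbb H^2$ the assumption of finite energy leaves no room. The function
$$Q(x)=e^{i\theta}\frac{4r}{1+r^2}$$
is a stationary solution of (\ref{scalar}) with $\kappa=-1$, as both sides equal $-8(1+r^2)^{-2}Q$. Equation (\ref{nls}) is preserved by the pseudo-conformal transformation
\begin{equation}\label{pc}
w^\sharp(t,x)=\frac1{it}e^{i|x|^2/4t}\,w\Big(-\frac1t,\frac xt\Big).
\end{equation}
So $Q^\sharp$ yields a smooth radial Schr\"odinger map into $\mathbb H^2$ with $|\nabla u|=4r/(t^2+r^2)$. It blows up at $t=0$, and its energy diverges only logarithmically.

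Our starting point is the work of Miao, Xu and Zhao \cite{MXZ} on the radial mass-critical Hartree equation. They carried the method of Kenig and Merle \cite{KM}, Tao, Visan and Zhang \cite{TVZ}, and Killip, Tao and Visan \cite{KTV} over to a non-local nonlinearity, by letting the symmetry compensate for the loss of locality. Radial profiles separate in the time variable alone, so they decouple through any spatial kernel. Moreover, Shao's estimate and the weighted Strichartz estimate provide a gain without any pointwise product of two waves. We use these ideas in Sections 3, 4 and 8. For the scalar equation (\ref{scalar}), minimal blowup solutions were also constructed in \cite{GK}.

\begin{definition}[Almost periodicity]
Let $D_\rho f(x)=\rho^{-1}f(x/\rho)$. A solution $w$ on $I$ is almost periodic modulo scaling if, for every sequence $t_n\in I$, there are $\rho_n>0$ such that a subsequence of $D_{\rho_n}^{-1}w(t_n)$ converges in $L^2$.
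\end{definition}

\begin{theorem}[Reduction]\label{reduction}
If $L(M)=\infty$ for some $M$, then there is a non-zero maximal-lifespan solution which is almost periodic modulo scaling.
\end{theorem}

As in \cite{KTV,MXZ}, the decisive property of such a solution is that it does not radiate.

\begin{proposition}\label{norad}
Let $w$ be a maximal-lifespan solution on $I$ which is almost periodic modulo scaling. Then there are $t_n\in I$ such that
\begin{equation}\label{nr}
\lim_{n\to\infty}\int_{|x|\ge\varepsilon\langle t_n\rangle}|w(t_n,x)|^2dx=0\qquad\text{for every }\varepsilon>0 .
\end{equation}
\end{proposition}

\begin{theorem}[Rigidity]\label{rigid}
A solution of (\ref{nls}) that satisfies (\ref{nr}) along some sequence of times is zero.
\end{theorem}

These three statements give Theorem \ref{main}(i). The new difficulty lies in the last one. In \cite{KTV,MXZ,GK} the absence of radiation is turned into additional regularity, after which a virial identity applies. Here no conserved quantity at the level of $\dot H^1$ is available, and the virial identity for (\ref{scalar}) is
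$$\frac{d^2}{dt^2}\int|x|^2|w|^2dx=\int\big(8|\nabla w|^2+2\kappa|w|^4\big)dx .$$
When $\kappa<0$ and the mass is large, the right side has no sign.

We exploit the absence of radiation in another way. For the free equation, the pairing of $w$ with a free Gaussian wave is conserved, and (\ref{nr}) forces it to vanish. We construct nonlinear substitutes for these pairings that are exactly conserved and are continuous on all of $\cH$. They come from a Lax pair whose spectral parameter $\lambda=1/(4(t-\zeta))$ moves with time.

Such a Lax pair for the radial Heisenberg model goes back to Mikhailov and Yaremchuk \cite{MY}; see also \cite{PL}. The Lie-theoretic setting is that of Fordy and Kulish \cite{FK}. Non-real spectral parameters were used to obtain low-regularity conservation laws in \cite{KVZ2,KT}, and for $\mathbb H^2$ our pairings are related to the entropy function of Bessonov and Denisov \cite{BD}. A conjugacy like that of Theorem \ref{main}(iii) was obtained for the Davey--Stewartson II equation in \cite{NRT}.

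Here is the plan of the paper. Section 2 contains the gauge transformation and the basic estimates. Section 3 treats stability and profile decomposition, and Section 4 proves Theorem \ref{reduction} and Proposition \ref{norad}. The conserved pairings are built in Section 5, and Theorem \ref{rigid} is proved in Section 6. Section 7 identifies the scattering operator. Section 8 proves Theorem \ref{growth}.

\section{Preliminaries}

\subsection{Notation}
Constants may always depend on $\cN$. Any other dependence is shown by a subscript, as in $\lesssim_M$, or is stated. We write $\|\cdot\|_p$ for the $L^p$ norm in the spatial variable, $\langle t\rangle=(1+t^2)^{1/2}$, and $P_N$, $N\in2^{\mathbb Z}$, for radial Littlewood--Paley projections.

\subsection{Symmetric spaces and the Coulomb gauge}
We take the following facts from \cite[Chapters IV, V, VIII]{He}. The universal cover of $\cN$ is the product of a flat space $\C^k$ and irreducible Hermitian symmetric spaces. Maps on $I\times\R^2$ lift to the cover, and both (\ref{sm}) and (\ref{nls}) split along the factors. On the flat factor they are linear. So we assume from now on that $\cN=G/K$ is irreducible.

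The Lie algebra $\fg=\fk\oplus\fp$ is then simple, with $[\fk,\fp]\subset\fp$ and $[\fp,\fp]=\fk$. The tangent space at the base point is $\fp$, and $R(X,Y)=-\ad[X,Y]$ on $\fp$. There is an element $Z$ in the center of $\fk$ with $\ad Z=J$ on $\fp$. We identify $(\fp,J)$ with $(\C^n,i)$. Let $\iota=1$ if $\cN$ is compact and $\iota=-1$ otherwise. The Killing form equals $-\iota c_0\fB$, where $c_0>0$ and the invariant form $\fB$ restricts to the metric on $\fp$. Moreover $\fB(\fk,\fp)=0$, and $\iota\fB$ is positive definite on $\fk$.

For $X,Y\in\fp$ put $B(X,Y)=[X,JY]\in\fk$ and $B(X)=B(X,X)$. The form $B$ is symmetric because $[Z,[X,Y]]=0$. Hence
\begin{equation}\label{B}
B(X,JX)=0,\qquad B(e^{\varphi J}X)=B(X),\qquad \fB(B(X),Z)=|X|^2 .
\end{equation}
In this notation
\begin{equation}\label{A}
F(w)=-J[A(w),w],\qquad A(w)(x)=\int_1^\infty B(w(\rho x))\frac{d\rho}\rho-\frac12B(w(x)).
\end{equation}

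Let $u_0$ be smooth and radial. Choose a lift $g_0(0)\in G$ of $u_0(0)$, and lift $u_0$ horizontally along rays. This gives a smooth radial map $g_0:\R^2\to G$ with $g_0^{-1}dg_0=q_0\,dr$ and $q_0\in\fp$. Set $w_0=e^{i\theta}q_0$.

\begin{lemma}[Coulomb gauge]\label{gauge}
The map $u_0$ is regular if and only if $w_0\in H^\infty$. In that case (\ref{sm}) has a regular radial solution $u$ on $I\ni0$ if and only if the solution $w$ of (\ref{nls}) exists on $I$. The solution $u$ is unique, $|\nabla u|=|w|$, and $\|D^k\nabla u\|_2\sim_k\|\nabla^kw\|_2$.
\end{lemma}

\begin{proof}
The form $g_0^{-1}dg_0$ has no $\fk$-component. So in this frame covariant derivatives are ordinary derivatives, and $\partial_ju_0$ has coordinates $\psi_j=x_jq_0/r$. We have $w_0(x_1,\pm x_2)=\psi_1(x)\pm i\psi_2(x)$, which gives the statements about norms.

Let $u$ be a regular radial solution. Lift $u(t,0)$ smoothly, starting from $g_0(0)$, and then lift horizontally along rays. We get a smooth radial $g$ with
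\begin{equation}\label{mc}
g^{-1}dg=q\,dr+(A+\psi)\,dt,\qquad A\in\fk,\quad q,\psi\in\fp .
\end{equation}
Equation (\ref{sm}) and the Maurer--Cartan equation read
\begin{equation}\label{sys}
\psi=J(q_r+q/r),\qquad q_t+[A,q]=\psi_r,\qquad A_r=[\psi,q].
\end{equation}
Since $B$ is symmetric, $[\psi,q]=-\frac12\partial_rB(q)-B(q)/r$. Therefore $A=A(w)+A_\infty(t)$ with $A_\infty$ continuous. Replacing $g$ by $gk(t)$, where $k'=-A_\infty k$ and $k(0)=1$, removes $A_\infty$. The middle equation in (\ref{sys}) is now (\ref{nls}). Thus $w$ is determined by $w_0$, and $g$ is determined by (\ref{mc}).

Conversely, let $w$ solve (\ref{nls}) with $w_0\in H^\infty$. It is smooth by Theorem \ref{local}. Put $A=A(w)$ and $\psi=J(q_r+q/r)$. Then (\ref{sys}) holds, so the right side of (\ref{mc}) is a smooth flat form on $I\times\R^2$. Integrate it with $g(0,0)=g_0(0)$ and take $u=gK$.
\end{proof}

\subsection{Strichartz estimates}

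\begin{lemma}[Strichartz and weighted Strichartz estimates]\label{str}
Let $iw_t+\Delta w=f$ on $I\ni t_0$, where $w(t)\in\cH$. Then on $I\times\R^2$,
$$\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^4_{t,x}}+\big\||x|^{\frac12}w\big\|_{L^4_tL^\infty_x}+\big\||x|^{-1}w\big\|_{L^2_{t,x}}\lesssim\|w(t_0)\|_2+\|f\|_{L^{4/3}_{t,x}} .$$
\end{lemma}

\begin{proof}
The first two bounds are classical. Up to a constant, $e^{i\theta}q\mapsto h=q/r$ is an isometry from $\cH$ onto the radial functions in $L^2(\R^4)$, and it intertwines the Laplacians. For radial $h$ on $\R^4$, both $\||y|^{3/2}e^{it\Delta}h\|_{L^4_tL^\infty_y}$ and $\||y|^{-1}e^{it\Delta}h\|_{L^2_{t,y}}$ are $O(\|h\|_2)$, by \cite{KVZ} and \cite{KY} respectively. This proves the last two bounds when $f=0$. The general case follows from the dual $L^4_{t,x}$ estimate and the Christ--Kiselev lemma \cite{CK}, since $4/3<2$.
\end{proof}

\begin{lemma}[Shao's estimate, \cite{Shao}]\label{shao}
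For $10/3<p<\infty$ and $f\in\cH$,
$$\|P_Ne^{it\Delta}f\|_{L^p_{t,x}}\lesssim_pN^{1-4/p}\|P_Nf\|_2 .$$
\end{lemma}

In \cite{Shao} this is stated for radial functions. The operator $(\partial_1+i\partial_2)|\nabla|^{-1}$ maps those unitarily onto $\cH$ and is bounded on $L^p$, which gives the version above.

\subsection{The nonlinearity}
Let $F(w_1,w_2,w_3)$ be the real trilinear form obtained by polarizing $B$ in (\ref{A}).

\begin{lemma}\label{nonlin}
For functions of the form $e^{i\theta}q(r)$,
\begin{equation}\label{tri}
\|F(w_1,w_2,w_3)\|_{4/3}\lesssim\prod_{j=1}^3\|w_j\|_4,\qquad
\|\nabla^kF(w)\|_{4/3}\lesssim_k\|w\|_4^2\|\nabla^kw\|_4 .
\end{equation}
\end{lemma}

\begin{proof}
By Minkowski's inequality, $f\mapsto\int_1^\infty f(\rho x)\,d\rho/\rho$ is bounded on $L^2(\R^2)$. This gives the first estimate. Next, $h=q/r$ satisfies
$$h(x)=\int_0^1\rho\,\big((\partial_1-i\partial_2)w\big)(\rho x)\,d\rho,$$
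so $\|\nabla^lh\|_4\lesssim\|\nabla^{l+1}w\|_4$. The gradient of the integral in (\ref{A}) is $-xB(h)$. By (\ref{B}) its two components are $-B(h,w)$ and $-B(Jh,w)$. The Leibniz rule and the inequality $\|\nabla^lw\|_4\lesssim\|w\|_4^{1-l/j}\|\nabla^jw\|_4^{l/j}$ now give $\|\nabla^jA(w)\|_2\lesssim\|w\|_4\|\nabla^jw\|_4$, and then the second estimate.
\end{proof}

Theorem \ref{local} follows from Lemmas \ref{str} and \ref{nonlin} by the usual contraction in $L^4_{t,x}$. Mass is conserved because $\ad A$ is skew on $\fp$. If $w\in C_tH^\infty$, then all spatial derivatives of $A(w)$ are bounded locally in time. Energy estimates for $x^\alpha\partial^\beta w$, by induction on $|\alpha|$, then show that the Schwartz class is preserved.

\section{Stability and concentration compactness}

\begin{lemma}[Stability]\label{stab}
Given $\Lambda,\varepsilon>0$, there is $\delta>0$ such that the following holds. Let $\tilde w\in C(I;\cH)$ solve $i\tilde w_t+\Delta\tilde w=F(\tilde w)+e$ with $S_I(\tilde w)\le\Lambda$. Let $0\in I$, and let $w_0\in\cH$ satisfy
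$$\|e\|_{L^{4/3}_{t,x}(I\times\R^2)}+\|e^{it\Delta}(w_0-\tilde w(0))\|_{L^4_{t,x}(I\times\R^2)}\le\delta .$$
Then the solution $w$ with data $w_0$ exists on $I$, and
$$\|w-\tilde w\|_{L^4_{t,x}}+\|F(w)-F(\tilde w)\|_{L^{4/3}_{t,x}}\le\varepsilon .$$
\end{lemma}

\begin{proof}
Cut $I$ into $O(1+\Lambda)$ intervals on which $\|\tilde w\|_{L^4_{t,x}}\le\eta$, where $\eta$ is a small constant. On an interval starting at $0$, the norm $X=\|w-\tilde w\|_{L^4_{t,x}}$ obeys $X\lesssim\delta+\eta^2X+X^3$ by (\ref{tri}). A continuity argument bounds $X$, and hence $\|F(w)-F(\tilde w)\|_{L^{4/3}_{t,x}}$, by $C\delta$. The hypothesis then holds at the start of the next interval with $C\delta$ in place of $\delta$, and we iterate.
\end{proof}

Together with Lemma \ref{str}, this shows that on any interval where $S_I(w)<\infty$, the solution depends continuously on the data in $L^\infty_tL^2_x\cap L^4_{t,x}$.

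\begin{lemma}[Inverse Strichartz estimate]\label{inv}
Let $f_n\in\cH$ satisfy $\|f_n\|_2\le1$ and $\|e^{it\Delta}f_n\|_{L^4_{t,x}}\ge\delta>0$. Then there are $t_n$ and $\rho_n$ such that a subsequence of $e^{-it_n\Delta}D_{\rho_n}^{-1}f_n$ has a weak limit of norm at least $c(\delta)>0$.
\end{lemma}

\begin{proof}
Put $v_N=P_Ne^{it\Delta}f_n$. Lemma \ref{shao} with $p=14/3$ and $p=7/2$ gives
$$\big\||v_{N'}||v_N|\big\|_{L^2_{t,x}}\lesssim(N'/N)^{1/7}\|P_{N'}f_n\|_2\|P_Nf_n\|_2\qquad(N'\le N).$$
By the square function estimate, Schur's test, and interpolation between $L^{7/2}$ and $L^\infty$,
$$\delta^4\lesssim\sum_{N'\le N}\big\||v_{N'}||v_N|\big\|_{L^2_{t,x}}^2\lesssim\sup_N\|v_N\|_{L^4_{t,x}}^2\lesssim\sup_N\big(N^{-1}\|v_N\|_{L^\infty_{t,x}}\big)^{1/4}.$$
So $|v_{N_n}(\tau_n,x_n)|\gtrsim_\delta N_n$ for some $N_n,\tau_n,x_n$. Since $|v_N|$ is radial, $|x||v_N|^2\lesssim\|v_N\|_2\|\nabla v_N\|_2\lesssim N$. Hence $N_nx_n$ is bounded, and we may assume that it converges. Take $\rho_n=1/N_n$ and $t_n=-N_n^2\tau_n$, and test against the kernel of $P_1$ centered at $N_nx_n$.
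\end{proof}

Removing weak limits of nearly maximal norm one after another, as in \cite{TVZ}, turns Lemma \ref{inv} into the following decomposition.

\begin{proposition}[Linear profiles]\label{prof}
A bounded sequence in $\cH$ has a subsequence such that, for each $l$,
$$f_n=\sum_{j=1}^lD_{\rho_n^j}e^{it_n^j\Delta}\phi^j+R_n^l,\qquad
M(f_n)=\sum_{j=1}^lM(\phi^j)+M(R_n^l)+o(1),$$
with $\phi^j\in\cH$ (possibly zero) and $\lim_l\limsup_n\|e^{it\Delta}R_n^l\|_{L^4_{t,x}}=0$. For each $j$, either $t_n^j\equiv0$ or $t_n^j\to\pm\infty$. For $j\ne k$,
\begin{equation}\label{orth}
\frac{\rho_n^j}{\rho_n^k}+\frac{\rho_n^k}{\rho_n^j}+\frac{|t_n^j(\rho_n^j)^2-t_n^k(\rho_n^k)^2|}{(\rho_n^j)^2}\to\infty .
\end{equation}
\end{proposition}

The next lemma is the observation of \cite{MXZ}. It uses nothing about the kernel in $F$ except the fixed-time bound (\ref{tri}).

\begin{lemma}[Decoupling in time]\label{dec}
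Let $v^j\in L^4_{t,x}$ have the form $e^{i\theta}q(t,r)$. Assume (\ref{orth}), and put $v_n^j(t)=D_{\rho_n^j}v^j(t/(\rho_n^j)^2+t_n^j)$. Then for each $l$,
$$\limsup_nS_\R\Big(\sum_{j\le l}v_n^j\Big)\le\sum_{j\le l}S_\R(v^j),\qquad
\Big\|F\Big(\sum_{j\le l}v_n^j\Big)-\sum_{j\le l}F(v_n^j)\Big\|_{L^{4/3}_{t,x}}\to0 .$$
\end{lemma}

\begin{proof}
Let $b^j(t)=\|v^j(t)\|_4$. Then
$$b_n^j(t):=\|v_n^j(t)\|_4=(\rho_n^j)^{-1/2}b^j\big(t/(\rho_n^j)^2+t_n^j\big).$$
Approximating $b^j$ in $L^4(\R)$ by bounded functions of compact support, we see from (\ref{orth}) that $\|b_n^jb_n^k\|_{L^2_t}\to0$ for $j\ne k$. The first quantity in the lemma is at most $\int(\sum_jb_n^j)^4dt$, in which the cross terms tend to zero. By (\ref{tri}), the second is bounded by a sum of terms $\|b_n^jb_n^kb_n^m\|_{L^{4/3}_t}$ with $j\ne k$.
\end{proof}

\section{Almost periodic solutions}

Let $m_0=\sup\{M:L(M)<\infty\}$. It is positive by Theorem \ref{local}.

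\begin{proposition}\label{ps}
Suppose that $m_0<\infty$. Let $w_n$ be solutions on intervals $I_n\ni0$ with $\limsup M(w_n)\le m_0$. Assume that $S_{I_n\cap[0,\infty)}(w_n)$ and $S_{I_n\cap(-\infty,0]}(w_n)$ both tend to infinity. Then there are $\rho_n$ such that a subsequence of $D_{\rho_n}^{-1}w_n(0)$ converges in $L^2$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prof} to $w_n(0)$, and suppose first that $M(\phi^j)<m_0$ for every $j$. By Theorem \ref{local} there is a solution $v^j$ with $\|v^j(t_n^j)-e^{it_n^j\Delta}\phi^j\|_2\to0$. It has mass $M(\phi^j)$, so it is global and $S_\R(v^j)<\infty$. Since $\sum_jM(\phi^j)\le m_0$, the small data bound gives $\sum_jS_\R(v^j)<\infty$.

Put $\tilde w_n^l=\sum_{j\le l}v_n^j+e^{it\Delta}R_n^l$. Then $\|\tilde w_n^l(0)-w_n(0)\|_2\to0$. By Lemma \ref{dec}, $\limsup_nS_\R(\tilde w_n^l)$ is bounded independently of $l$. By the same lemma and (\ref{tri}),
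$$\lim_l\limsup_n\|(i\partial_t+\Delta)\tilde w_n^l-F(\tilde w_n^l)\|_{L^{4/3}_{t,x}}=0 .$$
Lemma \ref{stab} now bounds $S_{I_n}(w_n)$ for large $n$, contrary to the hypothesis.

Hence one profile has mass $m_0$, and $w_n(0)=D_{\rho_n}e^{it_n\Delta}\phi+o(1)$ in $L^2$. If $t_n\to\pm\infty$, then $e^{it\Delta}w_n(0)\to0$ in $L^4_{t,x}$ on $\{\pm t\ge0\}$. Lemma \ref{stab} with $\tilde w=0$ again contradicts the hypothesis. So $t_n\equiv0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{reduction}.} Here $m_0<\infty$. Choose solutions with $M(w_n)\le m_0+1/n$ on compact intervals $I_n$ such that $S_{I_n}(w_n)\to\infty$. Translate time so that $t=0$ divides this integral into halves. After rescaling, Proposition \ref{ps} gives $w_n(0)\to w_0$ along a subsequence. Let $w$ be the maximal solution with data $w_0$. Its mass is at most $m_0$. By Lemma \ref{stab} its $L^4_{t,x}$ norm is infinite in both time directions, so $w\ne0$. Finally, Proposition \ref{ps} applies to $w(t_n+\cdot)$ for any sequence $t_n$ in the lifespan.\qed

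\medskip
\noindent{\it Proof of Proposition \ref{norad}.} We may assume that $w\ne0$. Choose $t_n\to\sup I$ and $\rho_n$ such that $D_{\rho_n}^{-1}w(t_n)\to\phi\ne0$. By stability, for some $\delta>0$ the solutions $w_n(t)=D_{\rho_n}^{-1}w(t_n+\rho_n^2t)$ exist on $[-\delta,\delta]$ and converge in $C([-\delta,\delta];L^2)$.

If $\sup I<\infty$, then $\delta\rho_n^2\le\sup I-t_n\to0$. If $\sup I=\infty$, we claim that $\rho_n^2=O(t_n)$. Otherwise $t_n/\rho_n^2\to0$ along a subsequence. For a fixed $t_*\in I$ we would then have
$$D_{\rho_n}^{-1}w(t_*)=w_n\big((t_*-t_n)/\rho_n^2\big)\to\phi .$$
This is impossible, because $\rho_n\to\infty$ makes the left side tend weakly to zero. In both cases $\rho_n=o(\langle t_n\rangle)$, which implies (\ref{nr}).\qed

\section{Conserved pairings}

In all computations in the complexification $\fg_\C$, the letter $i$ denotes its imaginary unit, and the complex structure of $\fp$ is written $J$. A bar is conjugation with respect to $\fg$, and $\fB$ is extended bilinearly. Let $\fp^\pm$ be the eigenspaces of $\ad Z$ with eigenvalues $\pm i$. The form $\fB$ vanishes on each of them and puts them in duality. The operator
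$$\Gamma=1+i\ad Z$$
has eigenvalues $0,1,2$ on $\fp^+,\fk_\C,\fp^-$. We write $Y_0,Y_1,Y_2$ for the corresponding components of $Y\in\fg_\C$. For $X\in\fp$, the operator $\ad X$ shifts this grading by $\pm1$. We use the Hermitian norm $|Y|^2=\sum_j|Y_j|^2$ determined by
\begin{equation}\label{herm}
\fB(Y,\bar Y)=|Y_0|^2+\iota|Y_1|^2+|Y_2|^2 .
\end{equation}
Let $\II:\fp^+\to\fg_\C$ be the inclusion. Linear maps $\fp^+\to\fg_\C$ carry the Hilbert--Schmidt norm.

Given $w=e^{i\theta}q\in\cH$, put $s=r^2$ and $a(s)=q(r)/(2r)$. Then
\begin{equation}\label{as}
4\pi\int_{s_0}^\infty s|a|^2ds=\int_{|x|^2\ge s_0}|w|^2dx,\qquad
4\pi\int_0^\infty|a|^2ds=\int\frac{|w|^2}{|x|^2}dx .
\end{equation}
We consider the linear system
\begin{equation}\label{ode}
y_s=[\lambda Z-a,y].
\end{equation}
For $Y=e^{-i\lambda s}y$ it becomes $Y_s=-i\lambda\Gamma Y-[a,Y]$. When $\im\lambda>0$, the Jost solution $Y[w](s,\lambda):\fp^+\to\fg_\C$ is defined by
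\begin{equation}\label{vol}
Y=\II+TY,\qquad (TY)(s)=\int_s^\infty e^{i\lambda(\sigma-s)\Gamma}[a(\sigma),Y(\sigma)]\,d\sigma .
\end{equation}

\begin{lemma}[Jost solutions]\label{jost}
There is $\eta_0>0$ such that the following holds. Let $M(w)\le M$, $\nu=\im\lambda>0$ and $s_0\ge0$, and suppose that
$$\eta:=\nu^{-1/2}\|a\|_{L^2(s_0,\infty)}\le\eta_0 .$$
Then (\ref{vol}) has a unique bounded solution on $[s_0,\infty)$ with $\Gamma Y\in L^2$. It extends to $(0,\infty)$, and
\begin{equation}\label{Yb}
|Y(s)-\II|\lesssim\eta\quad(s\ge s_0),\qquad |Y(s)|\lesssim_M(s_0/s)^{1/4}\quad(0<s\le s_0).
\end{equation}
For fixed $s>0$ and $\lambda$, the map $w\mapsto Y[w](s,\lambda)$ is continuous on $\cH$.
\end{lemma}

\begin{proof}
On $[s_0,\infty)$ use the norm $\|Y\|_\infty+\nu^{1/2}\|\Gamma Y\|_2$. Only $Y_1$ contributes to $(TY)_0$, so $|(TY)_0|\lesssim\|a\|_2\|Y_1\|_2$. The other two components are bounded by $C\int_s^\infty e^{-\nu(\sigma-s)}|a||Y|d\sigma$. By the inequalities of Cauchy--Schwarz and Young, $T$ has norm $O(\eta)$. This gives the solution, the first bound, and continuity with respect to $a\in L^2(s_0,\infty)$.

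Extend $Y$ by the differential equation. Since $\Gamma\ge0$, we have $\partial_s|Y|\ge-C|a||Y|$. Also $\int_s^{s_0}|a|\lesssim(M\log(s_0/s))^{1/2}$ by (\ref{as}). Gronwall's inequality gives the second bound. Finally $\eta^2\lesssim M/(\nu s_0)$, so one large $s_0$ serves for all $w$ of mass at most $M$, and continuity follows.
\end{proof}

By uniqueness, $Y$ does not depend on $s_0$. If $w/|x|\in L^2$, then $a\in L^2(0,\infty)$ and $Y$ is continuous up to $s=0$. In that case we may take $s_0=0$ for large $\nu$, and we obtain
\begin{equation}\label{high}
Y[w](0,\lambda)\to\II\qquad\text{as }\im\lambda\to\infty .
\end{equation}

Call $(\lambda,\be)$ {\it admissible} if $\pm\im\lambda>0$ and $\be\in\fp^\pm$. For the upper sign put $y(s;\lambda,\be)=e^{i\lambda s}Y(s,\lambda)\be$. For the lower sign put $y(s;\lambda,\be)=\overline{y(s;\bar\lambda,\bar\be)}$. In both cases $y$ solves (\ref{ode}).

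\begin{lemma}[The pairing]\label{pair}
For admissible $(\lambda,\be)$ and $(\mu,\bff)$, the limit
$$\Omega[w](\lambda,\be;\mu,\bff)=\lim_{s\to0}\fB\big(y(s;\lambda,\be),y(s;\mu,\bff)\big)$$
exists and is a continuous function of $w\in\cH$. Let $M(w)\le M$, $s_0>0$ and $\nu=\min(|\im\lambda|,|\im\mu|)$. If $\eta=\nu^{-1/2}\|a\|_{L^2(s_0,\infty)}\le\eta_0$, then
\begin{equation}\label{key}
\big|\Omega[w](\lambda,\be;\mu,\bff)-\fB(\be,\bff)\big|\lesssim_M\big(\eta+|\lambda-\mu|s_0\big)|\be||\bff| .
\end{equation}
\end{lemma}

\begin{proof}
Call the two solutions $y$ and $z$. Because $\fB$ is invariant, the potential $a$ drops out of the derivative:
$$\partial_s\fB(y,z)=(\lambda-\mu)\,\fB([Z,y],z).$$
By (\ref{Yb}), on $(0,s_0]$ the right side is $O_M\big(|\lambda-\mu|(s_0/s)^{1/2}|\be||\bff|\big)$. So the limit exists, and it is continuous in $w$ by dominated convergence. It differs from $\fB(y,z)(s_0)$ by $O_M(|\lambda-\mu|s_0|\be||\bff|)$.

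If $\lambda$ and $\mu$ lie in the same half-plane, then $\fB(\be,\bff)=0$ and $\fB(y,z)(s_0)=O(\eta|\be||\bff|)$. If $\im\lambda>0>\im\mu$, then
$$\fB(y,z)(s_0)=e^{i(\lambda-\mu)s_0}\big(\fB(\be,\bff)+O(\eta|\be||\bff|)\big),$$
and $|e^{i(\lambda-\mu)s_0}-1|\le|\lambda-\mu|s_0$. The remaining case is symmetric.
\end{proof}

We now let the spectral parameter move. For $\zeta\notin\R$ put
$$\lambda_\zeta(t)=\frac1{4(t-\zeta)},\qquad\text{so that}\quad\lambda_\zeta'=-4\lambda_\zeta^2 .$$
For each $t$, the map $\zeta\mapsto\lambda_\zeta(t)$ sends each open half-plane onto itself.

\begin{lemma}[Evolution]\label{evol}
Let $w$ be a Schwartz solution of (\ref{nls}) on $I\ni0$. With $A$ and $\psi$ as in (\ref{A}) and (\ref{sys}), define $\gamma:I\to G$ by $\gamma^{-1}\gamma'=(A+\psi)(t,0)$ and $\gamma(0)=1$. Then for $\im\zeta>0$,
\begin{equation}\label{ev}
Y[w(t)](0,\lambda_\zeta(t))=\Ad\gamma(t)^{-1}\,Y[w(0)](0,\lambda_\zeta(0)).
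\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_\zeta(t)$, and set
$$U=q-2\lambda rZ,\qquad V=A+\psi-2\lambda rq+4\lambda^2r^2Z .$$
Since $[A,Z]=0$ and $[\psi,Z]=q_r+q/r$, we find
\begin{align*}
U_t&=q_t+8\lambda^2rZ,\\
V_r&=A_r+\psi_r-2\lambda(rq_r+q)+8\lambda^2rZ,\\
[V,U]&=[A+\psi,q]-2\lambda(rq_r+q).
\end{align*}
Hence $U_t-V_r+[V,U]=0$ by (\ref{sys}). In other words, $\partial_t+\ad V$ commutes with $\partial_r+\ad U$.

Let $Y(t,r)=Y[w(t)](r^2,\lambda_\zeta(t))$ and $y=e^{i\lambda r^2}Y$. Equation (\ref{ode}) says that $(\partial_r+\ad U)y=0$. So $(\partial_t+\ad V)y=:e^{i\lambda r^2}W$ solves (\ref{ode}) too. Explicitly,
$$W=Y_t-4i\lambda^2r^2\Gamma Y+[A+\psi-2\lambda rq,Y].$$
The functions $a$ and $a_t$ are bounded and rapidly decreasing. By (\ref{vol}) and its time derivative, so are $Y-\II$ and $Y_t$. Thus $W\to0$ as $r\to\infty$, and therefore $W=TW$. This is a Volterra equation with integrable kernel, so $W=0$. At $r=0$ we obtain $Y_t=-[(A+\psi)(t,0),Y]$, which is (\ref{ev}).
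\end{proof}

\begin{proposition}[Conservation]\label{cons}
For every solution $w$ of (\ref{nls}), and all admissible $(\zeta,\be)$ and $(\zeta',\bff)$, the quantity $\Omega[w(t)](\lambda_\zeta(t),\be;\lambda_{\zeta'}(t),\bff)$ is independent of $t$.
\end{proposition}

\begin{proof}
After a time translation we may assume that $0\in I$. For Schwartz solutions the claim follows from (\ref{ev}), because $\Ad\gamma(t)$ is real, preserves $\fB$, and does not depend on $\zeta$. By Lemma \ref{stab}, on compact intervals any solution is a limit in $C_tL^2_x$ of Schwartz solutions. Now use the continuity of $\Omega$.
\end{proof}

\section{Absence of non-radiating solutions}

We need a uniqueness result of Borg--Marchenko type, for which we give a direct proof.

\begin{lemma}[Uniqueness]\label{uniq}
Let $w,\tilde w\in\cH$ with $w/|x|,\tilde w/|x|\in L^2$. If $Y[w](0,\lambda)=Y[\tilde w](0,\lambda)$ whenever $\im\lambda>0$, then $w=\tilde w$.
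\end{lemma}

\begin{proof}
In this proof constants may depend on $w$ and $\tilde w$. Take $\nu$ large, and let $\|\cdot\|$ be the $L^2$ norm in $\lambda$ on the line $\R+i\nu$. For fixed $\lambda$ on this line and $X\in L^2_s$, we have $|(TX)_0(s)|\lesssim\|a\|_{L^2(s,\infty)}\|X_1\|_{L^2_s}$. Together with (\ref{as}) and Young's inequality, this gives
$$\|(TX)_0\|_{L^2_s}\lesssim\|X_1\|_{L^2_s},\qquad\|\Gamma TX\|_{L^2_s}\lesssim\nu^{-1/2}\|X\|_{L^2_s}.$$
So on $L^2_s$ the operator $T$ has norm $O(1)$, and $T^2$ has norm $O(\nu^{-1/2})$. By Plancherel's theorem, $\|T\II\|_{L^2_{s,\lambda}}\lesssim\nu^{-1/2}$. Summing the Neumann series, we get
\begin{equation}\label{L2}
\|Y-\II\|_{L^2_{s,\lambda}}+\|\tilde Y-\II\|_{L^2_{s,\lambda}}\lesssim\nu^{-1/2}.
\end{equation}

Put $d=a-\tilde a$, $X=Y-\tilde Y$ and $\delta=\|e^{-\nu s}d\|_{L^2_s}$. Then $X(0)=0$ and
$$X_s=-i\lambda\Gamma X-[a,X]-[d,\II]-H,\qquad H=[d,\tilde Y-\II].$$
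Here $[d,\II]$ takes values in $\fk_\C$, and $\int e^{-\nu s}\|H\|ds\lesssim\nu^{-1/2}\delta$ by (\ref{L2}). Let
$$\alpha=\sup_se^{-\nu s}\|X_1(s)\|,\qquad\beta^2=\int_0^\infty e^{-2\nu s}\big(\|X_0\|^2+\|X_2\|^2\big)ds<\infty .$$
Integrate the equation for $X_1$ from infinity. With $\ell(s)=\int_s^\infty e^{i\lambda(\sigma-s)}[d(\sigma),\II]\,d\sigma$, we obtain
\begin{equation}\label{X1}
e^{-\nu s}\|X_1(s)-\ell(s)\|\lesssim\beta+\nu^{-1/2}\delta .
\end{equation}
By Plancherel's theorem $e^{-\nu s}\|\ell(s)\|\lesssim\delta$, so $\alpha\lesssim\beta+\delta$. Next integrate the equation for $X_0$ from $s=0$, and the equation for $X_2$ from infinity. This gives
$$e^{-\nu s}\big(\|X_0(s)\|+\|X_2(s)\|\big)\lesssim\int_0^\infty e^{-\nu|s-\sigma|}\big(\alpha|a(\sigma)|+e^{-\nu\sigma}\|H(\sigma)\|\big)d\sigma .$$
Young's inequality yields $\beta\lesssim\nu^{-1}(\alpha+\delta)$, and hence $\beta\lesssim\nu^{-1}\delta$. Since $X_1(0)=0$, estimate (\ref{X1}) now shows that $\|\ell(0)\|\lesssim\nu^{-1/2}\delta$.

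On the other hand $|[d,\II]|\gtrsim|d|$ for $d\in\fp$. Indeed, if $d$ commutes with $\fp^+$, then by conjugation it commutes with $\fp$, and $d=0$ by (\ref{B}). So Plancherel's theorem gives $\|\ell(0)\|\gtrsim\delta$. For large $\nu$ we conclude that $\delta=0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{rigid}.} Fix admissible $(\zeta,\be)$ and $(\zeta',\bff)$. With constants depending on $\zeta$ and $\zeta'$,
$$|\im\lambda_\zeta(t)|\sim|\im\lambda_{\zeta'}(t)|\sim\langle t\rangle^{-2},\qquad|\lambda_\zeta(t)-\lambda_{\zeta'}(t)|\lesssim\langle t\rangle^{-2}.$$
Apply (\ref{key}) at time $t_n$ with $s_0=\varepsilon^2\langle t_n\rangle^2$. By (\ref{as}) and (\ref{nr}),
$$\eta\lesssim\varepsilon^{-1}\|w(t_n)\|_{L^2(|x|\ge\varepsilon\langle t_n\rangle)}\to0 .$$
So the conserved quantity in Proposition \ref{cons} differs from $\fB(\be,\bff)$ by $O(\varepsilon^2)$. Since $\varepsilon$ is arbitrary,
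\begin{equation}\label{triv}
\Omega[w(t)](\lambda,\be;\mu,\bff)=\fB(\be,\bff)
\end{equation}
for all $t$ in the lifespan and all admissible pairs.

By Lemma \ref{str} we can fix a time $t$ at which $w(t)/|x|\in L^2$. Let $\im\lambda>0$ and $\be\in\fp^+$, and put $X=Y[w(t)](0,\lambda)\be-\be$. Let $\im\mu\to\pm\infty$ in (\ref{triv}) and use (\ref{high}). We find that $\fB(X,\bff)=0$ for all $\bff\in\fp^\pm$, so $X\in\fk_\C$. Next take $(\mu,\bff)=(\bar\lambda,\bar\be)$ in (\ref{triv}). By (\ref{herm}) this gives $|\be|^2+\iota|X|^2=|\be|^2$, so $X=0$.

Thus $Y[w(t)](0,\lambda)=\II=Y[0](0,\lambda)$. Lemma \ref{uniq} gives $w(t)=0$, and hence $w\equiv0$.\qed

\medskip
Theorem \ref{reduction}, Proposition \ref{norad} and Theorem \ref{rigid} prove Theorem \ref{main}(i). Part (ii) follows from Theorem \ref{local} and Lemma \ref{gauge}.

\section{The scattering operator}

We now prove Theorem \ref{main}(iii). By part (i), Theorem \ref{local} and Lemma \ref{stab}, each of the two maps $w_0\mapsto w_\pm$ is a mass-preserving homeomorphism of $\cH$. By definition it sends $w(t)$ to $e^{it\Delta}w_\pm$. It remains to show that $w_+=w_-$. By continuity we may assume that $w$ is a Schwartz solution.

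The transformation (\ref{pc}) gives a solution $w^\sharp$ on each half-line $\{\pm t>0\}$. Indeed, $B$ is invariant under phase rotations, and the integral in (\ref{A}) commutes with dilations. Let $\mathcal Ff(x)=(4\pi)^{-1}\int e^{ix\cdot z/2}f(z)dz$, a unitary operator. The formula for the free propagator shows that
$$e^{-it\Delta}w^\sharp(t)=\mathcal F\big(e^{-i\tau\Delta}w(\tau)\big),\qquad\tau=-1/t .$$
Let $v^\pm$ be the global Schwartz solution that equals $w^\sharp$ on $\{\mp t>0\}$. Then $v^\pm(0)=\mathcal Fw_\pm$, and we must prove that $v^+(0)=v^-(0)$.

Take $t\in\{1,-1\}$. Since $w$ is odd in $x$, the potentials of $w^\sharp(t)$ and $w(-t)$ are related by
$$a^\sharp(s)=e^{\varphi(s)J}a(s),\qquad\varphi(s)=\frac{ts}4-\frac\pi2 .$$
We have $e^{-i\varphi\Gamma}=e^{-i\varphi}\Ad(\exp\varphi Z)$ and $e^{-i\varphi\Gamma}\II=\II$. The differential equation for $Y$ therefore gives
$$Y[w^\sharp(t)](s,\lambda+t/4)=e^{-i\varphi(s)\Gamma}\,Y[w(-t)](s,\lambda).$$
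Moreover $\lambda_\zeta(-t)+t/4=\lambda_{-1/\zeta}(t)$ when $t^2=1$. Hence
\begin{equation}\label{link}
Y[w^\sharp(t)](0,\lambda_{-1/\zeta}(t))=i\Ad\big(\exp(-\pi Z/2)\big)\,Y[w(-t)](0,\lambda_\zeta(-t)),\qquad t=\pm1 .
\end{equation}
Apply Lemma \ref{evol} to $v^+$ on $[-1,0]$, to $w$ on $[-1,1]$, and to $v^-$ on $[0,1]$. Join the three identities by (\ref{link}). The factors $i$ cancel, and we obtain an element $g\in G$, independent of $\zeta$, such that
$$Y[v^+(0)](0,\zeta/4)=\Ad g\;Y[v^-(0)](0,\zeta/4),\qquad\im\zeta>0 .$$
Let $\im\zeta\to\infty$. By (\ref{high}), $\Ad g$ is the identity on $\fp^+$. Being real, it is the identity on $\fp$, and hence on $\fk=[\fp,\fp]$. Lemma \ref{uniq} now gives $v^+(0)=v^-(0)$.\qed

\section{Growth of the spacetime bound}

This section proves Theorem \ref{growth}. By stability it suffices to consider a Schwartz solution $w$. Let $M=M(w)$ and
$$\mathcal M=\int_\R\int_{\R^2}\frac{|w|^2}{|x|^2}\,dxdt .$$

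\begin{lemma}\label{equiv}
We have $S_\R(w)\lesssim1+(1+M)^3\mathcal M$ and $\mathcal M\lesssim(1+M)(1+S_\R(w))$.
\end{lemma}

\begin{proof}
Divide $\R$ into intervals with $S_I(w)=1$, and one more with $S_I(w)\le1$. On each of them, all the norms in Lemma \ref{str} are $O(1+M^{1/2})$. This gives the second estimate. If $S_I(w)=1$, H\"older's inequality on $I\times\R^2$ gives
$$1\le\big\||x|^{\frac12}w\big\|_{L^4_tL^\infty_x}^2\big\||x|^{-1}w\big\|_{L^2_{t,x}}\|w\|_{L^\infty_tL^2_x}\lesssim(1+M)^{3/2}\big\||x|^{-1}w\big\|_{L^2_{t,x}}.$$
Square this and sum over the intervals.
\end{proof}

The quantity $\mathcal M$ can be computed from the initial data. Below, $a$ and $Y$ belong to $w(0)$. Since $a$ is bounded and rapidly decreasing, (\ref{vol}) defines $Y$ as a $C^1$ function of $\lambda$ on the closed upper half-plane. For fixed $\lambda$, both $Y-\II$ and $\partial_\lambda Y$ decrease rapidly in $s$.

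\begin{proposition}[Trace formula]\label{trace}
We have
\begin{equation}\label{tf}
\mathcal M=\frac{4\pi}{c_0}\int_\R\int_0^\infty\big(|Y_1|^2+2\iota|Y_2|^2\big)(s,\lambda)\,ds\,d\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Fix $t\ne0$ and put $\lambda=-1/(4t)$. In (\ref{ev}) take $\zeta=t+i\delta$ and let $\delta\downarrow0$. By (\ref{high}) we obtain $Y(0,\lambda)=\Ad\gamma(t)\,\II$. Differentiate in $t$, pair with the conjugate, and sum over an orthonormal basis $\be_j$ of $\fp^+$. Since $[\psi,\be_j]\in\fk_\C$, the result is
\begin{equation}\label{tr1}
\tr\big(\ad A(t,0)|_{\fp^+}\big)=\frac1{4t^2}\sum_j\fB\big(\partial_\lambda Y\be_j,\overline{Y\be_j}\big)(0,\lambda).
\end{equation}
For real $\lambda$, the operator $-i\lambda\Gamma-\ad a$ is skew with respect to the Hermitian form (\ref{herm}). Hence
$$\partial_s\fB\big(\partial_\lambda Y\be_j,\overline{Y\be_j}\big)=-i\fB\big(\Gamma Y\be_j,\overline{Y\be_j}\big).$$
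So the sum in (\ref{tr1}) equals $i\int_0^\infty(\iota|Y_1|^2+2|Y_2|^2)ds$.

For $X\in\fk$, the Killing form of $X$ and $Z$ equals $2i\tr(\ad X|_{\fp^+})$. By (\ref{B}) and (\ref{A}), the left side of (\ref{tr1}) is therefore $\frac{i\iota c_0}2\int_0^\infty|q(t,r)|^2dr/r$. Integrate in $t$ and use $d\lambda=dt/(4t^2)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{growth}: upper bounds.} By (\ref{tf}), $\mathcal M\lesssim\iint|Y-\II|^2dsd\lambda$. For real $\lambda$ and an interval $I=[s,s']$, let $\Phi_I$ be the propagator that takes $Y(s')$ to $Y(s)$. Write
$$\Phi_I=e^{i\lambda|I|\Gamma}+\Xi_I .$$
The first term is unitary and fixes $\II$. In operator norm, $1+|\Xi_I|\le\exp(C\|a\|_{L^1(I)})$ by Gronwall's inequality. The part of $\Xi_I$ that is linear in $a$ is
$$\Xi_I^1=\int_Ie^{i\lambda(\sigma-s)\Gamma}\ad a(\sigma)\,e^{i\lambda(s'-\sigma)\Gamma}d\sigma .$$
Since $\ad a$ shifts the grading by $\pm1$, Plancherel's theorem gives $\|\Xi_I^1\|_{L^2_\lambda}\lesssim\|a\|_{L^2(I)}$. By Duhamel's formula, $\Xi_I-\Xi_I^1=\int_I\Phi_{[s,\sigma]}\ad a(\sigma)\,\Xi^1_{[\sigma,s']}d\sigma$. Therefore
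\begin{equation}\label{Xi}
\|\Xi_I\|_{L^2_\lambda}\lesssim\|a\|_{L^2(I)}\Big(1+\|a\|_{L^1(I)}\sup_{\lambda\in\R,\ I'\subset I}|\Phi_{I'}|\Big).
\end{equation}
Let $I_j=[2^js,2^{j+1}s]$ for $j\ge0$, and let $m(s)^2=\int_s^{2s}\sigma|a|^2d\sigma$. Then
$$\|a\|_{L^1(I_j)}+(2^js)^{1/2}\|a\|_{L^2(I_j)}\lesssim m(2^js),\qquad
\sum_jm(2^js)^2+\int_0^\infty m(s)^2\frac{ds}s\lesssim M .$$
For $p\ge2$ put $m_p(s)=\sum_{j\ge0}2^{-j/p}m(2^js)$. By the inequalities of Cauchy--Schwarz and Minkowski,
\begin{equation}\label{mp}
\|m_p\|_\infty\lesssim(pM)^{1/2},\qquad\|m_p\|_{L^2(ds/s)}\lesssim pM^{1/2}.
\end{equation}
Note also that $Y(s)=\lim_l\Phi_{I_0}\cdots\Phi_{I_l}\II$.

If $\iota=1$, every $\Phi_I$ is unitary, so $|Y-\II|\lesssim\sum_j|\Xi_{I_j}|$. By (\ref{Xi}) and (\ref{mp}),
$$\mathcal M\lesssim(1+M)\|m_2\|_{L^2(ds/s)}^2\lesssim M(1+M).$$
Lemma \ref{equiv} then gives $L(M)\lesssim(1+M)^5$. This covers all targets of non-negative curvature, since they have no factor with $\iota=-1$.

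In general we expand an exponential, as in the proof of Trudinger's inequality. We have $|Y-\II|\lesssim e^{b}-1$, where $b=\sum_jb_j$ and $b_j=\log(1+|\Xi_{I_j}|)$. The bounds above give
$$\|b_j\|_{L^\infty_\lambda}\lesssim m(2^js),\qquad\|b_j\|_{L^2_\lambda}^2\lesssim e^{C\sqrt M}(2^js)^{-1}m(2^js)^2 .$$
Interpolating and summing in $j$, we find that $\|b\|_{L^p_\lambda}^p\le C^pe^{C\sqrt M}s^{-1}m_p(s)^p$ for $p\ge2$. By (\ref{mp}), $\iint b^p\,d\lambda ds\le C^pe^{C\sqrt M}(pM)^{p/2}$. Since $(e^b-1)^2\le\sum_{p\ge2}(2b)^p/p!$ and $p!\ge(p/e)^p$,
$$\mathcal M\lesssim e^{C\sqrt M}\sum_{p\ge2}\Big(\frac{CM}p\Big)^{p/2}\lesssim e^{C'M}.$$
Lemma \ref{equiv} gives the exponential bound for $L$.\qed

\medskip
\noindent{\it Proof of Theorem \ref{growth}: lower bound.} Let $\cN=\mathbb H^2$, and fix a unit vector $X\in\fp$. Then $[X,JX]=-Z$ and $\fB(Z,Z)=-1$, and $\fp^+$ is spanned by the unit vector $\be=(X-iJX)/\sqrt2$. For large $\Lambda$, choose $\alpha\in C_c^\infty(1,\Lambda)$ with $0\le\alpha(s)\le4/s$ and $\int\alpha\ge3\log\Lambda$. Take the initial data with $a=\alpha X$. By (\ref{as}), $M\le64\pi\log\Lambda$.

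For real $\lambda$, the real vector $\xi=i[Y\be,\overline{Y\be}]$ solves (\ref{ode}) and equals $Z$ for $s\ge\Lambda$. Write $\xi=\xi^0Z-\xi^1JX+\xi^2X$. Then
$$|Y_1|^2-2|Y_2|^2=-\fB(\Gamma Y\be,\overline{Y\be})=-1-\fB(Z,\xi)=\xi^0-1 .$$
With a prime for $-\partial_s$, equation (\ref{ode}) reads
$$(\xi^0)'=\alpha\xi^1,\qquad(\xi^1)'=\alpha\xi^0+\lambda\xi^2,\qquad(\xi^2)'=-\lambda\xi^1 .$$
In particular $(\xi^0)^2-(\xi^1)^2-(\xi^2)^2=1$. So $\xi^0\ge1$, and the integrand in (\ref{tf}) is non-negative. Furthermore,
$$\xi^0(s)=1+\int_s^\Lambda\alpha\xi^1d\sigma,\qquad\xi^1(s)=\int_s^\Lambda\cos(\lambda(\sigma-s))\,\alpha\xi^0d\sigma .$$
If $|\lambda|\le1/\Lambda$, the cosine is at least $1/2$. Comparing the iteration series term by term, we get for $0\le s\le1$
$$\xi^0(s)\ge\cosh\Big(\frac1{\sqrt2}\int\alpha\Big)\ge\frac{\Lambda^2}2 .$$
Hence $\mathcal M\gtrsim\Lambda$ by (\ref{tf}). Lemma \ref{equiv} gives $1+L(64\pi\log\Lambda)\gtrsim\Lambda/\log\Lambda$, which is the claim.\qed

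\end{document}
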